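\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathsf{D}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Universality of distances in critical digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
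Given a graph with $n$ vertices, keep each orientation of each edge independently with probability $p$. We show, under a triangle condition, that if critical unoriented percolation on the graph has the Erd\H{o}s--R\'enyi scaling limit, then the oriented distances divided by $n^{1/3}$ also have a scaling limit, which does not depend on the graph. In particular, the rescaled diameter of the critical random digraph on the hypercube converges in law, to the same limit as on the complete graph. We also show that oriented paths have length $O_\proba(n^{1/3})$ on every graph whose susceptibility has mean-field growth, including high-dimensional tori.
\end{abstract}

\section{Introduction}
The critical Erd\H{o}s--R\'enyi random graph is the reference model for a large universality class. Aldous \cite{Ald} found the limit of its component sizes, and Addario-Berry, Broutin and Goldschmidt \cite{ABG} found the limit of its components as metric spaces. The same limit has since appeared on graphs with a nontrivial geometry, notably on the hypercube in the work of Blanc-Renaudie, Broutin and Nachmias \cite{BBN}. It is natural to ask whether this universality survives when the edges are oriented.

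For a simple graph $G$ and $p\in[0,1]$, let $G_p$ be bond percolation on $G$, and let $\vec G_p$ be the random digraph which contains each of the two orientations of each edge independently with probability $p$. When $G$ is complete these are $G(n,p)$ and $\vec G(n,p)$.

The phase transition of $\vec G(n,p)$ was located by Karp \cite{Karp} and \L uczak \cite{Luc}, and its critical window by \L uczak and Seierstad \cite{LS}. Goldschmidt and Stephenson \cite{GS} obtained the scaling limit of the strongly connected components, and Donderwinkel and Xie \cite{DX} extended it to the directed configuration model. These components do not determine the diameter, since long paths need not stay in them. Blanc-Renaudie \cite{BR} proved that the diameter and the longest path of the critical $\vec G(n,p)$ are $O_\proba(n^{1/3})$, and asked for a scaling limit of the whole digraph. All these works concern models without an underlying geometry. To our knowledge, even the order of the diameter was unknown on the hypercube and on tori.

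Here we show that the oriented scaling limit follows from the unoriented one. We write $m$ for the maximal degree of $G$ and, when $G$ is finite, $n$ for its number of vertices and $N:=n^{1/3}$. In a digraph, $d(x,y)$ is the length of a shortest oriented path from $x$ to $y$, or $\infty$ if there is none, and the diameter is the largest finite value of $d$. A \emph{trail} is a path whose edges are distinct (a saop in \cite{BR}). Let $\L$ be the length of the longest trail and $\L(v)$ that of the longest trail starting from $v$, so that $\diam\le\L$. Let $\tau_p(x,y)$ be the probability that $x$ and $y$ are connected in $G_p$. We view $\tau_p$ as a matrix, and set $\chi(p):=\sup_x\sum_y\tau_p(x,y)$.

Let $\M_\lambda=(M_i,\mu_i)_{i\ge1}$ be the Gromov--Hausdorff--Prokhorov (GHP) limit of the ranked components of $G(n,1/n+\lambda n^{-4/3})$, with distances divided by $N$ and masses by $N^2$ \cite{Ald,ABG,ABGM}. Each $M_i$ is a compact real tree in which finitely many pairs of points are identified, and $\mu_i$ has no atom. The function $\kappa(\lambda):=\E\sum_i\mu_i(M_i)^2$ is finite and strictly increasing.

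\begin{theorem}\label{Thm1}
Fix $\lambda\in\R$. Let $G$ be the hypercube $\{0,1\}^m$, and define $p$ by $\chi(p)=\kappa(\lambda)n^{1/3}$. As $m\to\infty$, $n^{-1/3}\diam(\vec G_p)$ converges in law to a random variable $\Delta_\lambda\in(0,\infty)$. It is also the limit in law of $n^{-1/3}\diam(\vec G(n,1/n+\lambda n^{-4/3}))$.
\end{theorem}

This is a case of a general result about all macroscopic distances. We consider a sequence of finite graphs with $n\to\infty$, parameters $p_0=p_0(n)$ and a constant $C_0\ge1$. Let $W$ be the adjacency matrix divided by $m$. Our three assumptions only involve \emph{unoriented} percolation.
\begin{compactitem}
\item[(S)] $p_0\le1/2$, $mp_0\le C_0$, and $\chi((1-\eps)p_0)\le C_0/\eps$ for every $\eps\in(0,1]$.
\item[(T)] There are $\beta_n\to0$ such that, for every $q\le p_0$, all entries of $W\tau_q^3$ and of $\tau_qW\tau_q^2$ are at most $\beta_n+C_0\chi(q)^3/n$.
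\item[(U)] For every $\lambda\in\R$ there is $p(\lambda)=p_0(1+O(1/N))$ such that the rescaled components of $G_{p(\lambda)}$ converge in law to $\M_\lambda$, in the product GHP topology and with masses converging in $\ell^2$.
\end{compactitem}

Two typical vertices are not connected, so we sample many of them. Independently of the digraph, let $\A$ and $\B$ be two independent Poisson processes of pairs (vertex, label in $\R_+$), with intensity $N^{-2}$ times the product of counting measure and Lebesgue measure. Their points are called \emph{sources} and \emph{sinks}. Let $\A_s$ and $\B_s$ be those with label at most $s$, and define the finite point measure
\[ \D_s:=\sum_{a\in\A_s,\ b\in\B_s,\ d(a,b)<\infty}\delta_{(\mathrm{label}(a),\,\mathrm{label}(b),\,d(a,b)/N)} . \]
Weak convergence of $\D_s$ for every $s$ is the oriented analog of Gromov--Prokhorov convergence.

In $\M_\lambda$ we sample sources and sinks using $\sum_i\mu_i$. Along the length measure we also place independent Poisson processes of \emph{diodes}, at rate $K$ for each of the two directions, and of \emph{cuts}, at rate $K'$. A path is \emph{admissible} if it crosses no cut and crosses each diode only in its direction. Taking for $d(a,b)$ the smallest length of an admissible path, we get a point measure $\D_s(\lambda,K,K')$.

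\begin{theorem}\label{Thm2}
Assume (S), (T), (U), fix $\lambda\in\R$, and consider $\vec G_{p(\lambda)}$ as $n\to\infty$.
\begin{compactitem}
\item[(i)] For every $s>0$, $\D_s$ converges in law to a finite point measure $\D_s^\lambda$ whose law does not depend on the graphs. It is the limit in law, for the vague topology, of $\D_s(\lambda+K,K,0)$ as $K\to\infty$.
\item[(ii)] For every $\eta>0$, the following holds with probability tending to $1$ as $n\to\infty$ and then $s\to\infty$. Whenever $2\eta N<d(x,y)<\infty$, some geodesic from $x$ to $y$ is contained, apart from its first and last $\eta N$ edges, in a geodesic from a point of $\A_s$ to a point of $\B_s$.
\item[(iii)] Jointly with (i), $\diam(\vec G_{p(\lambda)})/N$ converges in law to $\Delta_\lambda\in(0,\infty)$, the limit in law as $s\to\infty$ of the largest distance in $\D^\lambda_s$.
\end{compactitem}
\end{theorem}

Part (ii) plays the role of the Hausdorff part of GHP convergence: it says that the sample misses no macroscopic distance. For the order of magnitude, the first assumption is enough.

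\begin{theorem}\label{Thm3}
If $G$ is finite and satisfies (S), and $p\le p_0(1+\Lambda/N)$ with $\Lambda\ge0$, then both in $\vec G_p$ and in $G_p$ we have $\E[\L]\le Cn^{1/3}$, where $C$ only depends on $C_0$ and $\Lambda$.
\end{theorem}

By comparison with a branching process, (S) holds with $p_0=1/m$ on every graph with $m\ge2$, which recovers the two main theorems of \cite{BR}. It also holds with $p_0=p_c(\Z^d)$ on the tori $(\Z/\ell\Z)^d$ for $d\ge11$, because it holds on $\Z^d$ \cite{AN,FH} and the susceptibility of a quotient is smaller \cite{BS}. For large $d$ and $p=p_c(\Z^d)$, the order $n^{1/3}$ is sharp, by \cite{HH} and Lemma \ref{BFS} below. We do not prove a limit law on tori, where (T) fails, nor a limit law for $\L$.

The main idea is that almost all edges may be made two-way. We show that $\vec G_p$ has nearly the same sampled distances as an unoriented percolation in which only a proportion of order $K/N$ of the open edges are one-way, with an error $O(1/K)$. That model is a function of unoriented critical percolation, so (U) applies to it.

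\paragraph{Plan of the paper} In Section \ref{sec:Reduction} we deduce the three theorems from four propositions. These are then proved in Sections \ref{sec:Long} to \ref{sec:Diodes}.

\section{Reduction to an unoriented problem}\label{sec:Reduction}
\subsection{Links and arcs}
Let $G_{q,r}$ be the following version of the resistor--diode networks of \cite{Red}. Independently, each edge carries a two-way \emph{link} with probability $q$, and each oriented edge carries a one-way \emph{arc} with probability $r$. An oriented edge is open if it carries a link or an arc, which has probability
\[ p=1-(1-q)(1-r). \]
So $G_{p,0}=G_p$ and $G_{0,p}=\vec G_p$, and reversing all arcs preserves the law. We write $x\to y$ if $d(x,y)<\infty$. The BK inequality will always be applied to the independent links and arcs, together with the indicators that a vertex carries a source or a sink. The next observation goes back to McDiarmid \cite{McD}.

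\begin{lemma}\label{BFS}
The breadth-first search from a vertex $x$ has the same law in $G_{q,r}$ as in $G_p$. In particular $\proba(x\to y)=\tau_p(x,y)$. If $G$ is finite, $\diam(\vec G_p)$ stochastically dominates $\diam(G_p)/2$.
\end{lemma}
\begin{proof}
The search only tests edges from a discovered vertex to an undiscovered one. So it tests each edge at most once, with success probability $p$. This remains true if we restart the search at an undiscovered vertex whenever it stops. No open edge leads from a tree of the resulting forest to a later tree, so heights in each tree are distances from its root. In $G_p$, one of the trees has height at least $\diam(G_p)/2$.
\end{proof}

We will often use \emph{thinning}. If an increasing event always has a witness made of at most $k$ links and arcs, then multiplying $q$ and $r$ by $\theta\le1$ multiplies its probability by at least $\theta^k$. For instance, under (S) and for $p\le p_0(1+O(1/N))$, thinning $G_p$ to $(1-1/N)p_0$ and using Lemma \ref{BFS} gives, for every fixed $L$ and every $x$,
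\begin{equation}\label{ball}
\E\,\#\{y:d(x,y)\le LN\}\le C_LN .
\end{equation}

\subsection{Long trails from one vertex, and why they imply Theorem \ref{Thm3}}
\begin{proposition}\label{Long}
Let $G$ be a finite or infinite graph satisfying (S). Both in $\vec G_{p_0}$ and in $G_{p_0}$, for every vertex $v$ and every $k\ge1$, we have $\proba(\L(v)\ge k)\le256\,C_0^4/k$.
\end{proposition}
\begin{remark}
For geodesics in high dimensions this is the intrinsic one-arm bound of Kozma and Nachmias \cite{KN}. With their lower bound, it follows that $\proba(\L(0)\ge k)\asymp1/k$ at criticality on $\Z^d$, $d\ge11$.
\end{remark}
\begin{proof}[Proof of Theorem \ref{Thm3}]
By Proposition \ref{Long} and thinning, there is $C_1=C_1(C_0,\Lambda)\ge1$ such that at $p$,
\begin{equation}\label{arm}
\proba(\L(v)\ge k)\le C_1/k\qquad\text{for all }v\text{ and }1\le k\le2N .
\end{equation}
The same holds for trails ending at $v$. We now count inner edges as in \cite{BR}. Let $k=\lceil N\rceil$. All but $2k$ edges $(x,y)$ of a trail are such that, disjointly, $(x,y)$ is open, a trail of length $k$ ends at $x$, and a trail of length $k$ starts from $y$. By the BK inequality, $\E[\L]\le2k+nmp(C_1/k)^2\le CN$.
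\end{proof}

\subsection{Adding diodes, and why it implies Theorems \ref{Thm1} and \ref{Thm2}}
We need three more results. The first one says that the sample sees every geodesic.

\begin{proposition}\label{Cover}
Under (S), the conclusion of Theorem \ref{Thm2} (ii) holds in $\vec G_p$ for $p\le p_0(1+O(1/N))$.
\end{proposition}

The second one is the heart of the paper. Let $\D_{s,L}$ be the restriction of $\D_s$ to distances at most $L$.

\begin{proposition}\label{Swap}
Assume (S) and (T), let $p=p_0(1+O(1/N))$, and fix $s,L>0$. There is $C$ such that, for $n$ large and all $q\ge0$, $r>0$ with $(1-q)(1-r)=1-p$, the laws of $\D_{s,L}$ in $\vec G_p$ and in $G_{q,r}$ are at total variation distance at most $Cp/(rN)$.
\end{proposition}

The third one concerns unoriented percolation.

\begin{proposition}\label{Diodes}
Assume (S), (T), (U), and fix $\lambda\in\R$, $s>0$ and $K,K'\ge0$. Independently, turn each open edge of $G_{p(\lambda)}$ into a diode with probability $(K+o(1))/N$ for each direction, or into a cut with probability $(K'+o(1))/N$. Then $\D_s$, computed with admissible paths, converges in law to $\D_s(\lambda,K,K')$.
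\end{proposition}

Complete graphs satisfy our assumptions with $p_0=1/n$ and $p(\lambda)=1/n+\lambda n^{-4/3}$. Indeed (S) was noted above, (T) holds because the entries of $W$ are at most $1/(n-1)$, and (U) is the definition of $\M_\lambda$.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Part (ii) is Proposition \ref{Cover}. For (i), fix $K>0$ and write $p=p(\lambda)$, $p'=p(\lambda+K)$. We first show that
\begin{equation}\label{window}
N(1-p/p')\to K .
\end{equation}
The mean total mass of $\D_s(\lambda,0,0)$ is $s^2\kappa(\lambda)$. So by Proposition \ref{Diodes} and monotonicity, $p<p'$ for $n$ large. Let $t\ge0$ be a subsequential limit of the bounded sequence in \eqref{window}. Since $G_p$ is obtained from $G_{p'}$ by independent cuts, $\D_s(\lambda+K,0,t)$ has the law of $\D_s(\lambda,0,0)$. The same argument on complete graphs shows that it has the law of $\D_s(\lambda+K-t,0,0)$. Hence $\kappa(\lambda+K-t)=\kappa(\lambda)$, and $t=K$.

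Now let $r:=(p'-p)/(1-p)\sim Kp/N$, and define $q$ by $(1-q)(1-r)=1-p$. In $G_{q,r}$, an edge is open in one given direction only with probability $(1-p)r=p'-p$, and is open in at least one direction with probability $p'$. So $G_{q,r}$ is $G_{p'}$ with diodes of probability $(K+o(1))/N$ for each direction. Let $F(\D)=\exp(-\int h\,d\D)$, with $h\ge0$ continuous and compactly supported. By Propositions \ref{Swap} and \ref{Diodes}, in $\vec G_p$,
\[ \limsup_{n\to\infty}\big|\E F(\D_s)-\E F(\D_s(\lambda+K,K,0))\big|\le C/K , \]
where $C$ does not depend on $K$. So both expectations converge, as $n\to\infty$ and as $K\to\infty$ respectively, to the same limit. Moreover $\D_s$ is tight for the weak topology, since $\D_{s,L}$ has bounded mean mass by \eqref{ball} and $\proba(\D_s\ne\D_{s,L})\le C/L$ by Theorem \ref{Thm3}. This proves (i).

Let $\Delta(s')$ be the largest distance in $\D_{s'}$, or $0$ if $\D_{s'}=0$. For $s\le s'$, the pair $(\D_s,\Delta(s'))$ converges in law by (i). By (ii), $\diam(\vec G_p)/N-\Delta(s')$ tends to $0$ in probability as $n\to\infty$ and then $s'\to\infty$. The convergence in (iii) follows. The limit is finite by Theorem \ref{Thm3}, and positive by Lemma \ref{BFS} and (U).
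\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
It remains to check the assumptions on the hypercube. Define $p_0$ by $\chi(p_0)=\lambda_0N$, with $\lambda_0$ a small constant. By \cite{BCHSS1,BCHSS2}, we have $mp_0\to1$, $\chi((1-\eps)p_0)\le C/\eps$, and
\[ \tau_q^3(x,y)\le\mathbf 1_{x=y}+C/m+C\chi(q)^3/n\qquad\text{for all }q\le p_0 . \]
This gives (S). It also gives (T), since $W$ and $\tau_q$ commute on a Cayley graph of an abelian group. Define $p(\lambda)$ by $\chi(p(\lambda))=\kappa(\lambda)N$. The convergence in (U) is the main result of \cite{BBN}. By (S), $p(\lambda)\ge p_0(1-O(1/N))$. Finally $\chi((1+\eps)p_0)\sim4\eps^2n$ whenever $1/N\ll\eps\ll1$, by \cite{HN}, so $p(\lambda)\le p_0(1+O(1/N))$.
\end{proof}

\section{Proof of Proposition \ref{Long}}\label{sec:Long}
We combine the counting of inner edges with the relative entropy method of Dewan and Muirhead \cite{DM} and Hutchcroft \cite{Hut}. The proof is the same in the two models. Let $\pi_q(k):=\sup_v\proba_q(\L(v)\ge k)$, and let $q=(1-\eps)p_0$.

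If a trail of length $2k$ starts from $v$, each of its first $k$ edges $(x,y)$ is such that, disjointly, $v\to x$, the edge is open, and a trail of length $k$ starts from $y$. By the BK inequality and Lemma \ref{BFS},
\begin{equation}\label{halving}
k\,\pi_q(2k)\le mq\,\chi(q)\,\pi_q(k)\le(C_0^2/\eps)\,\pi_{p_0}(k).
\end{equation}

The event $\{\L(v)\ge2k\}$ is decided by the search which reveals, one by one, the edges leaving the vertices at distance less than $2k$ from $v$. Under $\proba_q$ it reveals at most $m\chi(q)$ edges on average. The relative entropy of a Bernoulli$(q)$ variable with respect to a Bernoulli$(p_0)$ variable is at most $(p_0-q)^2/(p_0(1-p_0))\le2p_0\eps^2$. By the chain rule, the relative entropy $H$ of the search under $\proba_q$ with respect to $\proba_{p_0}$ is at most $2mp_0\eps^2\chi(q)\le2C_0^2\eps$. Relative entropy dominates the squared Hellinger distance, so $(\sqrt{\proba_{p_0}(E)}-\sqrt{\proba_q(E)})^2\le H$ for every event $E$ decided by the search. Hence
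\begin{equation}\label{entropy}
\pi_{p_0}(2k)\le2\pi_q(2k)+4C_0^2\eps .
\end{equation}

For $k\ge8C_0^2$, take $\eps=8C_0^2/k$. By \eqref{halving} and \eqref{entropy}, $u(k):=k\pi_{p_0}(k)$ satisfies $u(2k)\le u(k)/2+64C_0^4$. For smaller $k$ we have $u(2k)\le16C_0^2$. So $u\le128C_0^4$ on the powers of $2$, and the result follows since $\pi_{p_0}$ is nonincreasing. \qed

\section{Proof of Proposition \ref{Cover}}\label{sec:Cover}
As in \cite{BR} we use chaining, but here we halve the density of the sinks and of the sources in turn.

We first fix the geodesics. Enumerate the oriented edges of $G$ as $e_1,e_2,\dots$, and among the shortest open paths from $x$ to $y$ let $\gamma_{x,y}$ be the one minimizing $\sum_{i:e_i\in\gamma}2^{-i}$. A subpath of a chosen geodesic is a chosen geodesic. So the paths $\gamma_{x,\cdot}$ form a tree $\T_x$ rooted at $x$, and likewise for the paths $\gamma_{\cdot,y}$. For fixed $x$, let $\F_j$ be generated by the edges leaving the vertices at distance less than $j$ from $x$. It determines $\T_x$ up to height $j$.

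The next lemma adapts the thin level argument of Nachmias and Peres \cite{NP}. In this section the constants do not depend on $s$.

\begin{lemma}\label{Thick}
Let $s\ge1$ and let $1\le t\le2N$ be an integer. Given $\F_j$, a vertex $z$ at height $j$ in $\T_x$ has a descendant at height $j+3t$ and no descendant in $\B_s$ with probability at most $(C/t)e^{-ct\sqrt s/N}$.
\end{lemma}
\begin{proof}
Let $Z_i$ be the number of descendants of $z$ at height $i$. If $Z_{i+h}>0$, one of these $Z_i$ vertices starts a path of length $h$ whose edges are not revealed in $\F_i$. So by \eqref{arm},
\begin{equation}\label{survive}
\proba(Z_{i+h}>0\mid\F_i)\le C_1Z_i/h\qquad\text{for }1\le h\le2N .
\end{equation}
In particular $Z_{j+t}>0$ with probability at most $C_1/t$. We condition on $\F_{j+t}$ and on this event, and we set $w:=tN/\sqrt s$. Given the digraph, if $z$ has more than $w$ descendants, then none is in $\B_s$ with probability at most $e^{-sw/N^2}=e^{-t\sqrt s/N}$.

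It remains to bound the probability that $Z_{j+3t}>0$ and $z$ has at most $w$ descendants. This forces $w\ge t$. Call $i$ \emph{thin} if $Z_i\le w/t$. At least $t$ heights in $[j+t,j+3t)$ must be thin. Let $h:=\lceil2C_1w/t\rceil\le3C_1w/t$. We may assume $h\le t$, since otherwise $t\sqrt s/N=t^2/w<3C_1$ and there is nothing more to prove. Let $i_1$ be the first thin height from $j+t$ on, and $i_{k+1}$ the first one from $i_k+h$ on. At least $t/h$ of these stopping times are less than $j+3t$, and all of those but the last satisfy $Z_{i_k+h}>0$. By \eqref{survive}, this has probability at most $2^{1-t/h}$, and $t/h\ge t\sqrt s/(3C_1N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cover}]
Fix $L$. For $1\le s\le2N^3$ let $t_s:=\lceil Ns^{-1/4}\rceil\le2Ns^{-1/4}$. Let $E_s$ be the event that, for every $a\in\A_{2s}$, each vertex of $\T_a$ having a descendant $4t_s$ levels higher has a descendant in $\B_s$, and that the same holds after reversing the edges and exchanging $\A$ and $\B$.

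If a vertex of $\T_a$ violates this, then the next $t_s$ vertices on its long branch all satisfy the event of Lemma \ref{Thick}. There are $2sN$ points in $\A_{2s}$ on average. So by \eqref{ball} and Markov's inequality,
\[ \proba(E_s^c,\ \L\le LN)\le2\cdot2sN\cdot\frac{C_LN}{t_s}\cdot\frac C{t_s}e^{-cs^{1/4}}\le C'_Ls^{3/2}e^{-cs^{1/4}} . \]
Fix $s_0\ge1$, and let $s_k=2^ks_0$ for $0\le k\le k^*$, where $k^*$ is the first index with $s_k\ge N^3$. With probability at least $1-2ne^{-N}$, every vertex carries a point of $\A_{s_{k^*}}$ and a point of $\B_{s_{k^*}}$. By Theorem \ref{Thm3}, this event and all the $E_{s_k}$ hold with probability at least
\[ 1-C/L-C'_L\sum_{k\ge0}s_k^{3/2}e^{-cs_k^{1/4}}-o(1), \]
which is close to $1$ if $L$ and then $s_0$ are large.

We work under these events. Let $s=s_k$, $a\in\A_{2s}$ and $b\in\B_{2s}$, with $8t_s<d(a,b)<\infty$. The vertex of $\gamma_{a,b}$ lying $4t_s$ steps before $b$ has a descendant $b'\in\B_s$ in $\T_a$. So $\gamma_{a,b'}$ contains all of $\gamma_{a,b}$ except its last $4t_s$ edges. In the same way there is $a'\in\A_s$ such that $\gamma_{a',b'}$ contains all of $\gamma_{a,b'}$ except its first $4t_s$ edges. Starting from any $\gamma_{x,y}$, we apply this for $k=k^*-1,\dots,0$. We lose at most $\sum_k4t_{s_k}\le CNs_0^{-1/4}$ edges at each end of $\gamma_{x,y}$, which is less than $\eta N$ for $s_0$ large.
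\end{proof}

\section{Proof of Proposition \ref{Swap}}\label{sec:Swap}
We keep $p$ fixed and differentiate in $r$. McDiarmid \cite{McD} used such an edge-by-edge exchange to obtain inequalities between oriented and unoriented models. Here we need the size of the error. It is controlled by $\rho(r)$, the maximum over $u$ of the probability that, in $G_{q,r}$, a path of length at most $LN$ goes from $\A_s$ to $u$ and a path of length at most $LN$ goes from $u$ to $\B_s$.

\begin{lemma}\label{Russo}
Let $F$ be a measurable function of $\D_{s,L}$ with values in $[0,1]$. For fixed $p$, its expectation in $G_{q,r}$ satisfies $|\frac d{dr}\E F|\le mn\,\rho(r)^2$.
\end{lemma}
\begin{proof}
The edges are independent. Each one is open in the states $\rightarrow$, $\leftarrow$, $\leftrightarrow$, $\emptyset$ with respective probabilities $(1-p)r$, $(1-p)r$, $p-(1-p)r$, $1-p-(1-p)r$. Writing $F_e^\bullet$ for the value of $F$ when $e$ is put in state $\bullet$, we get
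\[ \frac d{dr}\E F=(1-p)\sum_e\E\big[F_e^\rightarrow+F_e^\leftarrow-F_e^\leftrightarrow-F_e^\emptyset\big]. \]
There are at most $mn/2$ edges, and the bracket lies in $[-2,2]$. So it is enough to show that it is nonzero with probability at most $\rho(r)^2$.

Let $e=\{u,v\}$, and compute $d$ with $e$ in state $\emptyset$. A geodesic uses at most one orientation of $e$. So if opening $(u,v)$ alone does not change $\D_{s,L}$, then $F_e^\rightarrow=F_e^\emptyset$ and $F_e^\leftrightarrow=F_e^\leftarrow$, and the bracket vanishes. The same holds for $(v,u)$. Hence if the bracket is nonzero, there are $a,a'\in\A_s$ and $b,b'\in\B_s$ such that
\begin{equation}\label{shortcut}
d(a,u)+1+d(v,b)<d(a,b),\qquad d(a',v)+1+d(u,b')<d(a',b'),
\end{equation}
and both left-hand sides are at most $LN$. Take geodesics $I_u$ from $a$ to $u$, $O_v$ from $v$ to $b$, $I_v$ from $a'$ to $v$, and $O_u$ from $u$ to $b'$. We claim that $I_u\cup O_u$ and $I_v\cup O_v$ have no common vertex $x$.
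\begin{compactitem}
\item If $x\in I_u\cap O_v$, then $d(a,b)\le d(a,x)+d(x,b)\le d(a,u)+d(v,b)$.
\item If $x\in I_u\cap I_v$ and $d(x,v)\le d(x,u)$, then $d(a,b)\le d(a,x)+d(x,v)+d(v,b)\le d(a,u)+d(v,b)$.
\item If $x\in O_u\cap O_v$ and $d(u,x)\le d(v,x)$, then $d(a,b)\le d(a,u)+d(u,x)+d(x,b)\le d(a,u)+d(v,b)$.
\end{compactitem}
Each case contradicts \eqref{shortcut}, and the remaining ones follow by exchanging $(u,a,b)$ and $(v,a',b')$. So the events defining $\rho(r)$ at $u$ and at $v$ occur disjointly, and the BK inequality concludes.
\end{proof}

The BK inequality does not bound $\rho(r)$ directly, because the path to $u$ and the path from $u$ may share many edges. They can share a stretch of links, but the incoming path has to bypass every arc of the outgoing path that it needs to go back over. These bypasses form a lace in the sense of Brydges and Spencer \cite{BrS}.

\begin{lemma}\label{Lace}
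Let $p=1-(1-q)(1-r)$, and let $\alpha$ be the largest entry of $W\tau_p^3$ and $\tau_pW\tau_p^2$. If $\alpha\,rm\chi(q)\le1/4$, then in $G_{q,r}$, for every $u$,
\[ \sum_{a,b}\proba(a\to u\text{ and }u\to b)\le2\chi(q)\chi(p)^2 . \]
\end{lemma}
\begin{proof}
Take open paths without repeated vertices, $I$ from $a$ to $u$ and $O=(o_0,\dots,o_\ell)$ from $u$ to $b$. Both use a link whenever there is one. Call $j$ a \emph{one-way step} if there is no link between $o_j$ and $o_{j+1}$.

Cut $I$ at its visits to $O$. Each piece goes from some $o_h$ to some $o_i$, except the initial piece, which goes from $a$ to some $o_i$ and for which we set $h=\infty$. A piece \emph{covers} $j$ if $i\le j<h$. Since $I$ ends at $o_0$, every $j\in\{0,\dots,\ell\}$ is covered. Distinct pieces use distinct edges. Moreover, the initial piece and the pieces covering a one-way step use no link or arc of $O$. Indeed, such a piece can only use an edge of $O$ if it is that one-way step taken backward, and then it uses the opposite arc.

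Set $h_0=0$. As long as $h_{k-1}<\infty$, let $j_k$ be the first one-way step with $j_k\ge h_{k-1}$, or $\ell$ if there is none. Among the pieces covering $j_k$, select the one with the largest $h$, and denote its indices by $(h_k,i_k)$. The procedure stops when the initial piece is selected. By maximality of $h_k$, as long as $h_k<\infty$,
\[ i_k\le j_k<h_k\le j_{k+1}\qquad\text{and}\qquad j_k<i_{k+1}\le j_{k+1} . \]
Let $z_k:=o_{i_k}$ and $y_k:=o_{\max(h_{k-1},i_k)}$. Between $o_{h_{k-1}}$ and $o_{j_k}$, the path $O$ only uses links. We now split $O$ at the points $y_k$ and bound the parts by the BK inequality and Lemma \ref{BFS}.

The first part is a path of links from $u$ to $y_1=z_1$. Summed over $y_1$, it contributes at most $\chi(q)$.

Next suppose $h_k<\infty$, and fix $(y_k,z_k)=(y,z)$. From $y$, the path $O$ follows links, then the arc at step $j_k$, and then goes on to $x:=o_{h_k}$. The $k$-th piece goes from $x$ to $z$. Let $\Gamma:=\tau_q(rmW)\tau_p$. There are two cases.
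\begin{compactitem}
\item If $h_k\le i_{k+1}$, then $O$ continues by links from $x$ to $y_{k+1}=z_{k+1}=:z'$. As $\tau_q\le\tau_p$, the total weight is at most
\[ \sum_{x,z'}\Gamma(y,x)\tau_p(x,z)\tau_q(x,z')\le rm\,(\tau_pW\tau_p^2)(y,z)\,\chi(q)\le\alpha\,rm\chi(q). \]
\item If $i_{k+1}<h_k$, then $O$ visits $z':=z_{k+1}$ between the arc and $x=y_{k+1}$. The total weight is at most
\[ \sum_{x,z'}\Gamma(y,z')\tau_p(z',x)\tau_p(x,z)=rm\,(\tau_qW\tau_p^3)(y,z)\le\alpha\,rm\chi(q). \]
\end{compactitem}
So each such $k$ contributes a factor at most $1/2$, uniformly in $(y,z)$.

Finally, when $h_k=\infty$, there remain a path from $y_k$ to $b$ and a path from $a$ to $z_k$. Summed over $a$ and $b$, they contribute at most $\chi(p)^2$. All these paths and arcs are disjoint. Summing from the last part to the first, and then over the number of selected pieces, we get $\chi(q)\chi(p)^2\sum_{k\ge0}2^{-k}$.
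\end{proof}

\begin{proof}[Proof of Proposition \ref{Swap}]
We thin the model so that Lemma \ref{Lace} applies. Let $\theta=1-K_0/N$, $\tilde q=\theta q$, $\tilde r=\theta r$, and
\[ \tilde p:=1-(1-\tilde q)(1-\tilde r)=\theta p+\theta(1-\theta)qr\le p\big(1-(1-p)K_0/N\big). \]
Given $K_1\ge1$, we can choose the constant $K_0$ so that $\tilde p\le p_0(1-K_1/N)$ for $n$ large. By (S) and (T),
\[ \chi(\tilde p)\le C_0N/K_1\qquad\text{and}\qquad\alpha\le\beta_n+C_0^4/K_1^3 , \]
where $\alpha$ is computed at $\tilde p$. Also $p_0-\tilde q\ge\tilde p-\tilde q\ge\tilde r/2$, so (S) gives $\chi(\tilde q)\le2C_0p_0/\tilde r$. Thus $\alpha\,\tilde rm\chi(\tilde q)\le2C_0^2\alpha\le1/4$ if $K_1$ and $n$ are large, uniformly in $r$.

The event defining $\rho(r)$ has a witness with at most $2LN$ links and arcs. By thinning and Lemma \ref{Lace},
\[ \rho(r)\le\theta^{-2LN}\,\frac{s^2}{N^4}\cdot2\chi(\tilde q)\chi(\tilde p)^2\le\frac{Cp}{rN^2} . \]
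By Lemma \ref{Russo}, the total variation distance is at most
\[ \int_r^pmn\,\frac{C^2p^2}{x^2N^4}\,dx\le C^2\,mp\cdot\frac p{rN} , \]
and $mp$ is bounded.
\end{proof}

\section{Proof of Proposition \ref{Diodes}}\label{sec:Diodes}
In this section $p=p(\lambda)$. We write $d_0$ for the unoriented distance, and geodesics and cycles refer to $G_p$ without its diodes and cuts. GHP convergence does not see short cycles, and a short cycle could let a path avoid a diode. The next lemma rules this out.

\begin{lemma}\label{Cycles}
Fix $0<\eta\le\xi\le1$. Call an open edge \emph{bad} if it lies on a cycle of length at most $\eta N$, and on a geodesic at distance at least $2\xi N$ from both ends. For $n$ large, the expected number of bad edges is at most $C\xi^{-2}(\beta_n+\eta^3)N$, where $C$ does not depend on $\xi,\eta$.
\end{lemma}
\begin{proof}
Let $\{u,v\}$ be bad, with geodesic $\gamma$. The rest of the cycle contains a path from a vertex $x$ of $\gamma$ before the edge to a vertex $y$ of $\gamma$ after it, with no other vertex on $\gamma$. As $\gamma$ is a geodesic, its part between $x$ and $y$ also has length at most $\eta N$. So the following occur disjointly: $\{u,v\}$ is open; paths of length at most $\eta N$ join $v$ to $y$, $y$ to $x$, and $x$ to $u$; and trails of length at least $\xi N$ start from $x$ and from $y$.

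By thinning to $q=p_0(1-1/(\eta N))$, each of the three short connections has probability at most $C\tau_q$. By the BK inequality and \eqref{arm}, the expected number of bad edges is at most $C(\xi N)^{-2}\,mp\,\operatorname{tr}(W\tau_q^3)$. By (S) and (T), the trace is at most $n(\beta_n+C_0^4\eta^3)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Diodes}]
Given the rescaled masses $x_i$ of the components, some component of rank larger than $k$ contains points of both $\A_s$ and $\B_s$ with probability at most $s^2\sum_{i>k}x_i^2$. By the $\ell^2$ convergence in (U), it is enough to treat the first $k$ components. Their diodes and cuts, which we call \emph{obstacles}, are independent, so we may treat them one at a time.

By (U) and Skorokhod's representation theorem, we may assume that the component $X_n$, with distance $d_0/N$ and with its sampled points, converges almost surely to $M=M_i$ with its sampled points, and that the labels agree for $n$ large. So there are maps $g_n:X_n\to M$ whose distortion tends to $0$, whose images become dense, and such that the images of the sampled points converge to those of $M$. Fix a source $a$ and a sink $b$. Let $\ell_n$ be their admissible distance in $X_n$ divided by $N$, and let $\ell$ be their admissible distance in $M$. We will couple the obstacles so that, for all such pairs, $\ell_n\to\ell$ in probability, with $\ell_n=\infty$ with high probability if $\ell=\infty$.

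\emph{Coupling.} Let $R\subset M$ be the image of the subtree spanned by the sampled points and the identified points. It is a finite metric graph, and $M$ consists of $R$ with countably many trees, each attached at one point. For each $\delta>0$, only finitely many of these trees have diameter above $\delta$. Let $\phi:M\to R$ be the $1$-Lipschitz map sending each tree to its point of attachment. Injective paths between points of $R$ stay in $R$, so $\ell$ only depends on the obstacles of $R$. Almost surely there are finitely many of them, and none is a point of attachment.

Subdivide $R$ so that the sampled points are vertices and each edge $\sigma$ is the unique geodesic of $M$ between its ends. Lift the vertices of $R$ to $X_n$, using the sampled points of $X_n$ where applicable, and lift each $\sigma$ to a geodesic $\gamma_\sigma$. By compactness and uniqueness of the geodesic, $g_n\circ\gamma_\sigma$ converges uniformly to $\sigma$. In particular two distinct lifts share $o(N)$ edges. The obstacles on the lifts therefore converge in law to independent Poisson processes on the edges $\sigma$. We couple them so that, for $n$ large, each $\gamma_\sigma$ carries the same sequence of obstacles as $\sigma$, with converging positions. An admissible injective path of $R$ then lifts to an admissible walk of $X_n$. Hence $\limsup\ell_n\le\ell$.

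\emph{Lower bound.} Fix $\delta>0$. For $\xi$ small, the obstacles of each $\gamma_\sigma$ are at distance at least $2\xi N$ from its ends with probability at least $1-\delta$, for $n$ large. Each open edge is an obstacle with probability $O(1/N)$. So by Lemma \ref{Cycles} and Theorem \ref{Thm3}, we can choose $\eta$ and $L$ such that, for $n$ large, the following holds with probability at least $1-3\delta$: no obstacle of a lift lies on a cycle of length at most $\eta N$, and $\L\le LN$ in $G_p$. It is enough to show that $\lim\ell_n\ge\ell$ along any subsequence on which this event holds and $\ell_n\le L$ converges.

Let $\omega_n$ be a shortest admissible path from $a$ to $b$, parametrized by length divided by $N$. Along a further subsequence, $g_n\circ\omega_n$ converges uniformly to a curve $\omega$ of $M$ from $a$ to $b$, of length at most $\lim\ell_n$. We show that $\phi\circ\omega$ crosses no obstacle in a forbidden direction, which gives $\ell\le\lim\ell_n$.

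Suppose it crosses an obstacle $z\in\sigma$ from right to left although this is forbidden. Let $f=\{f^-,f^+\}$ be the corresponding edge of $\gamma_\sigma$, with $f^-$ on the left, and let $B$ be the set of vertices of $X_n$ within distance $\eta N/3$ of $f$. Say that $y\in B$ is \emph{left} if $d_0(y,f^-)\le d_0(y,f^+)$, and \emph{right} otherwise. A left vertex has a geodesic to $f^-$ avoiding $f$, and a right vertex has one to $f^+$ avoiding $f$. Since $f$ lies on no cycle of length at most $\eta N$, it is the only open edge between a left and a right vertex of $B$.

Choose an interval $J\subset\sigma$ around $z$ such that $\phi^{-1}(J)$ is within distance $\eta/10$ of $z$. There are $t_1<t_2$ such that $\phi\circ\omega$ stays in $J$ on $[t_1,t_2]$, is strictly to the right of $z$ at $t_1$, and is strictly to the left of $z$ at $t_2$. For $n$ large, $\omega_n$ stays in $B$ on $[t_1,t_2]$. Let $w=\phi(\omega(t_1))$, and let $w_n$ be the corresponding vertex of $\gamma_\sigma$, which is right. In $M$, the point $\omega(t_1)$ is strictly closer to $w$ than to $z$. So for $n$ large, a geodesic from $\omega_n(t_1)$ to $w_n$ stays in $B$ and avoids $f$, and $\omega_n(t_1)$ is right. In the same way $\omega_n(t_2)$ is left. Hence $\omega_n$ crosses $f$ from right to left, which contradicts its admissibility.
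\end{proof}

\end{document}
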